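# Scattering for the three-dimensional Klein–Gordon–Zakharov and Zakharov systems without symmetry or spatial weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove small data global well-posedness and scattering for the 3D Klein–Gordon–Zakharov system in its scaling-critical Sobolev space. We also prove small data scattering for the 3D Zakharov system in translation-invariant Sobolev spaces. For both systems the results cover the energy space up to a logarithmic weight at zero frequency on the wave component. No symmetry, angular regularity or spatial weight is assumed.

## 1. Introduction

On $\mathbb R^{1+3}$ we consider the Klein–Gordon–Zakharov system
$$\partial_t^2u-\Delta u+u=-nu,\qquad \partial_t^2n-c^2\Delta n=\Delta(u^2),\qquad 0<c<1, \tag{KGZ}$$
with $u,n$ real, and the Zakharov system
$$i\partial_tu+\Delta u=nu,\qquad \partial_t^2n-\Delta n=\Delta|u|^2. \tag{Zak}$$
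Put $U=u-i\langle D\rangle^{-1}\partial_tu$ and $N=n-i(c|D|)^{-1}\partial_tn$, with $c=1$ for (Zak). The systems become
$$(\partial_t-i\langle D\rangle)U=i\langle D\rangle^{-1}(\operatorname{Re}N\operatorname{Re}U),\qquad(\partial_t-ic|D|)N=ic^{-1}|D|(\operatorname{Re}U)^2,$$
$$(\partial_t-i\Delta)u=-i(\operatorname{Re}N)u,\qquad(\partial_t-i|D|)N=i|D||u|^2 .$$

### Previous results

For (KGZ) with $(u,n)\in H^{s+1}\times H^s$, the scaling-critical index is $s=-\frac12$. Pecher [P] proved local well-posedness for $s>-\frac12$ and left the endpoint open. Ozawa, Tsutaya and Tsutsumi proved global existence for small energy [OTT2], and scattering for small smooth decaying data when $c=1$ [OTT1]. Guo, Nakanishi and Wang [GNW] proved scattering for small radial energy data. At critical regularity, scattering was known for radial data in dimensions $d\ge4$ (Kato [Ka]) and for general data in dimensions $d\ge5$ (Kato–Kinoshita [KK]).

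For (Zak), Bejenaru and Herr [BH] proved local well-posedness in $H^s\times H^l$ when
$$l>-\tfrac12,\qquad l\le s\le l+1,\qquad 2s>l+\tfrac12. \tag{1.1}$$
Small data scattering was known for radial data (Guo–Nakanishi [GN]), for spatially weighted data (Hani–Pusateri–Shatah [HPS]), and for data with angular regularity (Guo–Lee–Nakanishi–Wang [GLNW], Guo [G]). In June 2026 Candy and Nakanishi [CN] wrote: "It remains an open problem to prove small data scattering in the whole energy space or any translation-invariant space when $d=3$".

### New results

For $l\in\mathbb R$ and $0\le a<1$, let $W^l_a$ be the translation-invariant space with norm $\|w(|\xi|)\hat f\|_{L^2}$, where
$$w(r)=r^l\ \ (r\ge1),\qquad w(r)=\begin{cases}r^{-a},&a>0,\\ \log^{11}(e/r),&a=0,\end{cases}\ \ (r\le 1).$$
Thus $W^{-1/2}_{1/2}=\dot H^{-1/2}$, and $W^0_a=L^2\cap\dot H^{-a}$ for $a>0$.

We say that *small data scattering holds in* $\mathcal X$ if all sufficiently small data in $\mathcal X$ have a solution in $C(\mathbb R;\mathcal X)$ which approaches free solutions in $\mathcal X$ as $t\to\pm\infty$. The solutions we construct are unique in a small ball of the iteration space of Section 7, and depend analytically on the data.

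**Theorem 1.** *Let $0<c<1$, $s\ge-\frac12$ and $0\le a<1$. Small data scattering holds for (KGZ) with $(U,N)\in H^{s+1}\times W^s_a$. In particular it holds in the critical space*
$$(u,\partial_tu,n,\partial_tn)\in H^{1/2}\times H^{-1/2}\times\dot H^{-1/2}\times\dot H^{-3/2}.$$

**Theorem 2.** *Assume (1.1) and $0\le a<1$. Small data scattering holds for (Zak) with $(u,N)\in H^s\times W^l_a$. In particular it holds whenever*
$$\|u(0)\|_{H^1}+\big\|\log^{11}(e+|D|^{-1})N(0)\big\|_{L^2}$$
*is sufficiently small.*

**Corollary 3.** *(KGZ) is locally well-posed for arbitrary data in $H^{1/2}\times H^{-1/2}\times H^{-1/2}\times H^{-3/2}$. The existence time depends on the data and is locally uniform.*

Corollary 3 is the endpoint left open in [P]. Theorem 2 settles the translation-invariant part of the problem stated in [CN]. We do not remove the logarithm, so scattering in the whole energy space is not proved here. The power $11$ has not been optimized.

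### Method

The main external input is Bejenaru's trilinear restriction theorem [B]. Restriction estimates were transferred to $V^2$ spaces in the bilinear case by Candy and Herr [CH]. Recently Bejenaru, Borges and Chan [BBC] developed a trilinear transference theory and applied it to the quadratic NLS in 3D. We do not use their results.

For our systems, the hypotheses of [B] fail at collinear resonances, and every dyadic distance $\theta$ from these resonances is scale-critical. The constants also degenerate as the wave frequency tends to zero. We therefore prove two estimates at each scale $\theta$.

* An oscillatory estimate has the right constant, but holds only on intervals of polynomial length.
* A restriction estimate is global in time and loses polynomially, but is small unless all three waves concentrate.

Concentration can occur only on a few clusters of times, and different clusters use almost orthogonal parts of the data. This argument, related to Tao's $\varepsilon$-removal [T], gives a global estimate with logarithmic loss. We then sum over $\theta$ using the atomic decomposition of Keel and Tao [KT].

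## 2. The main estimate

A *profile* is a function $f:\mathbb R\to L^2(\mathbb R^3_\xi)$. Given a phase $\phi_j$, the wave with profile $f_j$ is
$$u_j(t,x)=\int e^{i(x\cdot\xi+t\phi_j(\xi))}f_j(t,\xi)\,d\xi .$$
It is *free* if $f_j=g_j$ is independent of $t$.

A *step function* is a finite sum $f=\sum_k1_{I_k}(t)g_k$ over disjoint bounded intervals. We write $\mathbf g=(g_k)_k$ for its vector of values and set
$$[f]=\|\mathbf g\|_{L^2}=\Big(\sum_k\|g_k\|_2^2\Big)^{1/2}.$$
The space $U^2$ is the atomic space generated by step functions with $[f]\le1$. The space $V^2\supset U^2$ consists of right-continuous functions of bounded 2-variation.

Fix an even smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $Q_{\le\nu}=\chi(D_t/\nu)$ and $Q_{>\nu}=1-Q_{\le\nu}$, acting on profiles. We use the following standard facts [HHK, §2].

* $Q_{\le\nu}$ is uniformly bounded on $U^2$ and $V^2$, and
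$$\|Q_{>\nu}f\|_{L^2_tL^2}\lesssim\nu^{-1/2}\|f\|_{V^2}. \tag{2.1}$$
* If $\|f\|_{V^2}\le1$ and $f$ is supported in a bounded interval, then there are step functions $f^n$ on that interval with
$$f=\sum_{n\ge0}f^n,\qquad[f^n]\lesssim1,\qquad\|f^n\|_{L^\infty_tL^2}\lesssim2^{-n}. \tag{2.2}$$
* For $G\in L^1([0,T];L^2)$,
$$\Big\|1_{[0,T)}\int_0^tG\Big\|_{U^2}\lesssim\sup_{\|h\|_{V^2}\le1}\Big|\int_0^T\langle G,h\rangle dt\Big|. \tag{2.3}$$

**Transference.** Suppose a bilinear Fourier multiplier in $x$ maps pairs of free waves to $L^2_{t,x}$ with constant $A$. Summing over the intervals of two atoms gives the same bound for $U^2$ profiles. Suppose also that the multiplier maps $L^4\times L^4\to L^2$, and that the free waves lie in $L^4_{t,x}$, all with constants at most $B$. Then the bound holds for $V^2$ profiles with constant
$$CA\log^2(2+B^3/A). \tag{2.4}$$
Indeed, after inserting (2.2), the $(n,n')$ term is $\lesssim\min(A,B^32^{-(n+n')/2})$.

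After rescaling the largest frequency to $1$, we have two cases.

* **(K)** $\phi(\xi)=E(\xi)=\sqrt{\mathfrak m^2+|\xi|^2}$, with $0<\mathfrak m\le1$, $c\in(0,1)$ fixed, and $\iota=1$.
* **(Z)** $\phi(\xi)=|\xi|^2$ and $E=\frac12$, with $0<c=\mathfrak m\le1$ and $\iota=0$.

In both cases $\nabla\phi=\xi/E$. Let $\phi_1,\phi_2\in\{\pm\phi\}$, with opposite signs in case (Z), and let $\phi_3=\pm c|\xi|$. Put $\Phi=\sum_j\phi_j(\xi_j)$ and
$$F_m(t)=\int_{\xi_1+\xi_2+\xi_3=0}e^{it\Phi}\,m\prod_{j=1}^3f_j(t,\xi_j),\qquad\Lambda_m=\int_{\mathbb R}F_m(t)\,dt,\qquad\Lambda=\Lambda_1 .$$
Thus $\Lambda$ is a constant multiple of $\int u_1u_2u_3\,dx\,dt$.

**Theorem 4.** *Let $f_1,f_2$ be supported where $|\xi|+\mathfrak m\sim1$, and let $f_3$ be supported where $|\xi|\sim\mu\lesssim1$. Assume all three have compact support in time. Put $R=2+(c\mu)^{-1}$. Then, uniformly in $\mathfrak m$ and $\mu$,*
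$$|\Lambda(f_1,f_2,f_3)|\lesssim(\log R)^{10}\prod_j\|f_j\|_{V^2}.$$

Sections 3–6 prove Theorem 4. Large constants $C$ and small exponents $\kappa>0$ may change from line to line, and $R^C$ absorbs constant factors. The constant $\epsilon_0>0$ is small and fixed. All symbols contain smooth cutoffs to slight enlargements $D_j$ of the three frequency regions.

## 3. A quantitative restriction estimate

We use the case $n=4$ of [B, Theorem 1.2].

**Theorem (Bejenaru).** *Let $\Sigma_1,\Sigma_2,\Sigma_3\subset\mathbb R^4$ be smooth compact pieces of hypersurface, with unit normals $\mathbf n_j$, shape operators $\mathsf S_j$ and extension operators $\mathcal E_j$. Suppose that for all choices of points on the $\Sigma_j$, all $j$, and all $v\perp\mathbf n_1,\mathbf n_2,\mathbf n_3$,*
$$|\mathbf n_1\wedge\mathbf n_2\wedge\mathbf n_3|\gtrsim1,\qquad|\mathbf n_1\wedge\mathbf n_2\wedge\mathbf n_3\wedge\mathsf S_jv|\gtrsim|v|.$$
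*Then $\|\prod_j\mathcal E_jg_j\|_{L^q(\mathbb R^4)}\lesssim\prod_j\|g_j\|_2$ for every $q>\frac{14}{15}$.*

Fix $q\in(\frac{14}{15},1)$. The next lemma deduces polynomial dependence on the surfaces from this qualitative statement.

**Lemma 5.** *There are $n_0$ and $C$ with the following property. Let $S\ge2$. Let $\psi_j$ be smooth real functions on $B(\zeta_j^0,1/S)\subset\mathbb R^3$ with $|\partial^\alpha\psi_j|\le S$ for $1\le|\alpha|\le n_0$. Put $v_j=\nabla\psi_j(\zeta^0_j)$, and suppose that*
$$(v_1-v_3)\times(v_2-v_3)=A\mathbf e,\qquad|\mathbf e|=1,\qquad A\ge S^{-1},\qquad|\partial_{\mathbf e}^2\psi_j(\zeta_j^0)|\ge S^{-1}.$$
*Then for vector-valued $\mathbf g_j$ supported in $B(\zeta_j^0,S^{-C})$,*
$$\Big\|\prod_j\Big|\int e^{i(x\cdot\zeta+t\psi_j)}\mathbf g_j\,d\zeta\Big|_{\ell^2}\Big\|_{L^q(\mathbb R^4)}\le S^C\prod_j\|\mathbf g_j\|_2 .$$

*Proof.* Use coordinates $(s_1,s_2,s_3,z)$ on $\mathbb R^4$, and let $\hat s_j$ denote $s$ with $s_j$ omitted. Consider the surfaces
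$$\Sigma_j(h_j):\quad s_j=z^2+h_j(\hat s_j,z),\qquad(\hat s_j,z)\in B(0,1).$$
We claim that for some $n$, every smooth triple with $\|h_j\|_{C^n(B(0,2))}\le2^{-3n^2}$ has trilinear $L^q$ constant at most $2^{n^2}$.

Otherwise choose a counterexample $h^{(n)}$ for every $n\ge10$. Multiply it by a fixed cutoff equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Set
$$h_j(\hat s,z)=\sum_n4^{-n}h_j^{(n)}\big(4^n(\hat s-b_n),2^nz\big),\qquad b_n=(2^{-n},0).$$
The summands have disjoint supports. The series converges in $C^\infty$, and $h_j$ is flat at $0$.

At the origin the three normals point along the $s_j$-axes, and each shape operator acts on the $z$-direction by $\pm2$. So Bejenaru's theorem applies near the origin. For large $n$, that neighbourhood contains translates of the images of $\Sigma_j(h_j^{(n)})$ under $(s,z)\mapsto(4^{-n}s,2^{-n}z)$. Translating a surface does not change $|\mathcal E_jg_j|$. Hence the constant for $h^{(n)}$ is $O(2^{Cn})$, a contradiction. This proves the claim.

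Now take $n_0=n+3$ and translate so that $\zeta_j^0=0$ and $\psi_j(0)=0$. On $(\tau,\zeta)$-space use the linear coordinates
$$s_j=\frac{2(\tau-v_j\cdot\zeta)}{\partial^2_{\mathbf e}\psi_j(0)},\qquad z=\mathbf e\cdot\zeta .$$
This map and its inverse have norm at most $S^C$, and $s=0$ implies $\zeta=z\mathbf e$. Substitute $(s,z)=(\rho^2s',\rho z')$. By Taylor's formula, $\tau=\psi_j(\zeta)$ becomes
$$s_j'=z'^2+O_{C^n}(\rho S^C)$$
on bounded sets. For $\rho=S^{-C'}$, the implicit function theorem puts us in the situation of the claim. All Jacobians lie between $S^{-C}$ and $S^C$, so the scalar estimate follows. Khintchine's inequality, with three independent sequences of signs, gives the vector-valued estimate. ∎

## 4. Geometry and $L^2$ estimates

### 4.1 Elementary bilinear bounds

By Plancherel and Cauchy–Schwarz, the square of the $L^2_{t,x}$ constant for a product of two free waves is at most a constant times
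$$\sup_{\tau,\zeta}\int\delta\big(\tau-\phi_i(\xi)-\phi_j(\zeta-\xi)\big)\,d\xi. \tag{4.1}$$
The integral may be restricted to the support of any bounded symbol that is present. With $\xi'=\zeta-\xi$, bipolar coordinates give
$$d\xi=2\pi|\zeta|^{-1}|\xi||\xi'|\,d|\xi|\,d|\xi'|,\qquad|\xi|\,d|\xi|=E\,d\phi .$$

For a free wave with phase $\pm\phi$ and data in a cube of side $\ell$, we obtain the familiar localized Strichartz bound
$$\|u\|_{L^4}^4\lesssim\ell\,(\sup E)\,\|g\|_2^4. \tag{4.2}$$
Indeed, on the surface $\phi+\phi'=\tau$ the sum $E+E'$ is constant, and $|\phi-\phi'|\lesssim\ell|\zeta|/(E+E')$. So (4.1) equals $2\pi|\zeta|^{-1}\int EE'd\phi\lesssim\ell\sup E$. The same proof works for the phase $|\xi|$, and gives $\|u_3\|_4^4\lesssim c^{-1}\mu^2\|g_3\|_2^4$.

In the setting of Theorem 4, free waves satisfy
$$\|P_{D_3}(u_1u_2)\|_{L^2}\lesssim\mu^{1/2}\|g_1\|_2\|g_2\|_2,\qquad\|P_{D_1}(u_2u_3)\|_{L^2}\lesssim\mu\|g_2\|_2\|g_3\|_2, \tag{4.3}$$
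and the same holds with $1$ and $2$ exchanged. Here $P_D$ is the frequency projection to $D$.

The first bound follows from (4.2) by decomposing into cubes of side $\mu$. For the second, bipolar coordinates bound (4.1) by $\mu^2/|\zeta|$, which suffices unless $|\zeta|\ll1$. In that case $\mathfrak m\sim c\sim1$. If $\mu\ll1$, then $|\nabla\phi_2|\le c/2$, and integrating in $|\xi_3|$ bounds (4.1) by $\mu^2$. If $\mu\sim1$, use the $L^4$ bounds.

### 4.2 Resonances

If $\phi_1=\phi_2$ in case (K), then $|\Phi|\ge(1-c)(E(\xi_1)+E(\xi_2))\gtrsim1$. Otherwise, by time reversal and exchange of indices, we may assume $(\phi_1,\phi_2,\phi_3)=(\phi,-\phi,c|\cdot|)$. Write
$$\xi=\xi_1,\qquad k=\xi_3=r\omega\ \ (|\omega|=1),\qquad\eta=-\xi_2=\xi+k .$$
Let $y$ be the common component of $\xi$ and $\eta$ orthogonal to $\omega$. Put $b=c-\Phi/r$ and $\gamma=1-\iota b^2$. We have
$$br=\phi(\eta)-\phi(\xi)=\frac{|\eta|^2-|\xi|^2}{E(\xi)+E(\eta)},\qquad E(\eta)-E(\xi)=\iota br .$$
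Therefore
$$\xi\cdot\omega=bE(\xi)-\tfrac12\gamma r,\qquad\eta\cdot\omega=bE(\eta)+\tfrac12\gamma r. \tag{4.4}$$
If $|\Phi|\lesssim\epsilon_0\mu$, then $\gamma\sim1$.

The velocities $v_j=\nabla\phi_j(\xi_j)$ are $\xi/E(\xi)$, $\eta/E(\eta)$ and $c\omega$. In the *near-resonant region* $|\Phi|\le2\epsilon_0\mu^2$, formula (4.4) gives
$$(v_2-v_3)\cdot\omega\sim\mu,\qquad(v_3-v_1)\cdot\omega\sim\mu, \tag{4.5}$$
both quantities being positive. Consequently, for $y\ne0$ and a unit vector $\mathbf e\perp\omega,y$,
$$(v_1-v_3)\times(v_2-v_3)=\pm A\mathbf e,\quad A\sim\mu|y|,\qquad|\partial_{\mathbf e}^2\phi_j(\xi_j)|\gtrsim R^{-1}. \tag{4.6}$$
The second derivatives here have size $1/E$ for $j=1,2$ and $c/r$ for $j=3$.

**Lemma 6.** *For $|m|\le1$ let*
$$\mathcal I(\sigma,k)=\int\delta(\Phi-\sigma)\,|m|\,|g_1(\xi)g_2(-\xi-k)|\,d\xi .$$

*(a) If $m$ is supported where $|\Phi|\le2\epsilon_0\mu^2$ and $|y|\sim\vartheta$, then $\sup_\sigma\|\mathcal I(\sigma,\cdot)\|_{L^2}\lesssim\|g_1\|_2\|g_2\|_2$, uniformly in $\vartheta$.*

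*(b) If $\mu\le\epsilon_0$ and $m$ is supported where $|\Phi|\lesssim\nu\lesssim\epsilon_0\mu$, then $\|\mathcal I\|_{L^2_{\sigma,k}}\lesssim\nu^{1/2}\|g_1\|_2\|g_2\|_2$.*

*Proof.* Split the plane $\omega^\perp$ into four quadrants and apply Cauchy–Schwarz in each. Using primes for a second pair $(\xi',\eta')$ with the same $k$, we get
$$\mathcal I^2\le4\iint_{y\cdot y'\ge0}\delta(\Phi-\sigma)\delta(\Phi'-\sigma)\,|mm'|\,|g_1(\xi)|^2|g_2(-\eta')|^2\,d\xi\,d\eta' .$$
We integrate in $k$ with $\xi$ and $\eta'$ fixed. Then
$$\nabla_k\Phi=c\omega-\frac{\eta}{E(\eta)},\qquad\nabla_k\Phi'=c\omega-\frac{\xi'}{E(\xi')} .$$
When $\Phi=\Phi'$ we have $b=b'$, so (4.4) gives
$$(\xi+\eta')\cdot\omega=b\,\big(E(\xi)+E(\eta')\big). \tag{4.7}$$
Note also that $|\xi|+c\gtrsim1$ in both cases (K) and (Z).

(a) We must bound $\int_\Gamma|W|^{-1}d\mathcal H^1$. Here $\Gamma$ is the relevant part of the curve $\{k:\Phi=\Phi'=\sigma\}$, and $W=\nabla_k\Phi\times\nabla_k\Phi'$ is tangent to $\Gamma$. By (4.5), the component of $W$ orthogonal to $\omega$ is
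$$W_\perp=\omega\times(A_1y+A_2y'),\qquad A_1,A_2\sim\mu .$$
Since $y\cdot y'\ge0$, we have $|W_\perp|\sim\mu\vartheta$. Hence
$$\int_\Gamma\frac{d\mathcal H^1}{|W|}=\int_\Gamma\frac{r\,|d\omega|}{|W_\perp|}\lesssim\vartheta^{-1}\int_\Gamma|d\omega| .$$
By (4.7), $|\xi|+|\eta'|\gtrsim|\xi|+|b|\gtrsim1$. Also $|\xi\times\omega|,|\eta'\times\omega|\lesssim\vartheta$. So $\omega$ stays in two caps of radius $O(\vartheta)$.

The curve $\Gamma$ is semialgebraic of bounded complexity, so almost every plane through the origin meets it in $O(1)$ points. Crofton's formula gives $\int_\Gamma|d\omega|\lesssim\vartheta$.

(b) We must bound $\int\delta(\Phi-\Phi')\,dk$ over the relevant set by $C\nu$. The function $\Phi'-\Phi$ is convex in $r$, and by (4.4) its $r$-derivative at a relevant zero is $\sim\mu$. So the integral is at most $C\mu$ times the measure of the admissible set of $\omega$.

By (4.7), the condition $y\cdot y'\ge0$, and (4.4),
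$$|\xi+\eta'|\gtrsim|y|+|b|\gtrsim|\xi|+c-O(\epsilon_0)\gtrsim1 .$$
Since $b=c+O(\nu/\mu)$, (4.7) confines $\omega$ to a spherical zone of height $O(\nu/\mu)$. Such a zone has area $O(\nu/\mu)$. ∎

### 4.3 Reduction to the near-resonant region

Put $\nu_0=\epsilon_0\mu^2/6$ and $f_j^0=Q_{\le\nu_0}f_j$. If $\mu\le\epsilon_0$, choose $\nu_1\in2^{\mathbb N}\nu_0$ with $\nu_1\sim\epsilon_0\mu$. Otherwise put $\nu_1=\nu_0$. By (2.1), (2.4) and (4.3), each of
$$\Lambda(Q_{>\nu_0}f_1,f_2,f_3),\qquad\Lambda(f_1^0,Q_{>\nu_0}f_2,f_3),\qquad\Lambda(f_1^0,f_2^0,Q_{>\nu_1}f_3)$$
is $O(\log^2R)\prod\|f_j\|_{V^2}$. If $\phi_1=\phi_2$, all remaining terms vanish, because $|\Phi|\gtrsim1$.

Otherwise consider the $O(\log R)$ terms
$$\Lambda\big(f_1^0,f_2^0,(Q_{\le\nu}-Q_{\le\nu/2})f_3\big),\qquad\nu_0<\nu\le\nu_1 .$$
In each we may insert the symbol $\chi(\Phi/6\nu)$. Together with the frequency cutoffs, this symbol has a Fourier transform of $L^1$ norm at most $R^C$. Thus Lemma 6(b), (2.1) and (2.4) bound each term by $O(\log^2R)\prod\|f_j\|_{V^2}$.

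In the last term $\Lambda(f_1^0,f_2^0,f_3^0)$ we may insert $m=\chi(\Phi/\epsilon_0\mu^2)$, with the frequency cutoffs. By dominated convergence we may again truncate the profiles in time. It therefore suffices to prove Theorem 4 for $\Lambda_m$.

Since $\max(|\xi_1|,|\xi_2|)\gtrsim\mu$, a smooth splitting lets us assume $|\xi_2|\gtrsim\mu$ on $D_2$. The other part is treated in the same way with $1$ and $2$ exchanged.

Finally, put $\rho=|y|^4+\Phi^2$ and decompose
$$m=\sum_{\theta\in2^{\mathbb Z},\ \theta\lesssim1}m_\theta,\qquad m_\theta=m\,\big(\chi(\rho/\theta^4)-\chi(16\rho/\theta^4)\big).$$

## 5. The estimate at one scale

Fix $\theta$. In this section $f_1,f_2,f_3$ are step functions with $[f_j]\le1$ and value vectors $\mathbf g_j$. All bounds are uniform in $\theta$ and in the number of steps.

### 5.1 Frequency boxes

Take a smooth partition of unity $\sum_\beta\chi_\beta(k)=1$ on $D_3$, adapted to the sets
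$$|r-r_\beta|\lesssim\theta^2,\qquad|\omega-\omega_\beta|\lesssim\theta .$$
Here $\beta=(r_\beta,\omega_\beta)$ runs over a product of $\theta^2$-separated radii and $\theta$-separated directions.

Define $p_1(r)$ by
$$p_1=cE(p_1\omega)-\tfrac12(1-\iota c^2)r,$$
and put $p_2=-p_1-r$ and $p_3=r$. Both $-p_1'$ and $-p_2'$ lie in $[\frac{1-\iota c}2,\frac{1+\iota c}2]$. So every $p_j$ is uniformly bi-Lipschitz.

On the support of $m_\theta$ we have $|y|\lesssim\theta$ and $|b-c|\lesssim R\theta^2$. Then (4.4) gives $\xi_j\cdot\omega=p_j(r)+O(R\theta^2)$. Let $L_\beta$ dilate by $\theta^2$ along $\omega_\beta$ and by $\theta$ on $\omega_\beta^\perp$. On the support of $m_\theta\chi_\beta$, the point $\xi_j$ lies well inside
$$B_{j\beta}=p_j(r_\beta)\omega_\beta+L_\beta B(0,CR),\qquad|B_{j\beta}|\le R^C\theta^4 .$$
We need two overlap bounds.

**(O1)** *A point $\xi$ with $|\xi|\gtrsim\mu$ lies in at most $R^C$ of the sets $B_{j\beta}$.*

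Indeed, $|\xi\times\omega_\beta|\lesssim R\theta$ leaves $R^C$ directions. For each of them, $\xi\cdot\omega_\beta=p_j(r_\beta)+O(R\theta^2)$ leaves $O(R)$ radii.

**(O2)** *For $0<\varepsilon\le1$ and each $\beta$, at most $(R/\varepsilon)^C$ indices $\beta'$ satisfy $|B_{1\beta}\cap B_{1\beta'}|>\varepsilon\theta^4$.*

Indeed, let $d=|\omega_\beta\times\omega_{\beta'}|$. The intersection has diameter $O(R\theta)$ and lies in two slabs of thickness $O(R\theta^2)$. Its volume is therefore $O(R^3\theta^5/d)$, which forces $d\lesssim R^3\theta/\varepsilon$. For each such direction, $\xi\cdot\omega_{\beta'}$ varies by $O(R\theta^2+R\theta d)$ on $B_{1\beta}$. This leaves $(R/\varepsilon)^C$ radii.

### 5.2 Measuring concentration

Let $\mathcal K_j$ be the family of convex sets $K$ of diameter at most $\epsilon_0\mu$ which meet $D_j$ and lie in some $B_{j\beta}$. For a scalar or vector-valued function $\mathbf g$ define
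$$\|\mathbf g\|_{j,t}=\theta^{-2}\sup_{K\in\mathcal K_j,\ x\in\mathbb R^3}\Big|\int_Ke^{i(x\cdot\xi+t\phi_j)}\mathbf g\,d\xi\Big|=\sup_{e\in\mathcal D_{j,t}}|\langle\mathbf g,e\rangle| .$$
Here $\mathcal D_{j,t}$ consists of the functions $\theta^{-2}1_Ke^{-i(x\cdot\xi+t\phi_j)}\mathbf z$, with $\mathbf z$ a unit vector. For $e\in\mathcal D_{j,t}$ and $e'\in\mathcal D_{j,t'}$,
$$\|e\|_2\le R^C,\qquad|\langle e,e'\rangle|\le R^C\big(\theta^2|t-t'|\big)^{-1/2}. \tag{5.1}$$

To prove the second bound, let $K\subset B_{j\beta}$. Choose a unit vector $\mathbf e$ orthogonal to $\omega_\beta$ and to one point of $K\cap D_j$. On $K$ we have $|\xi\cdot\mathbf e|\le\epsilon_0\mu$, and hence $|\partial_{\mathbf e}^2\phi_j|\gtrsim R^{-1}$. Each line parallel to $\mathbf e$ meets $K\cap K'$ in an interval, on which van der Corput's lemma gives $O((R/|t-t'|)^{1/2})$. The projection of $K$ along $\mathbf e$ has area $O(R^2\theta^3)$. This proves (5.1).

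We also use the following form of Bessel's inequality.

**(B)** *Suppose $\|g\|\le1$, $\|e_i\|\le A$, $|\langle g,e_i\rangle|\ge\varepsilon$ for $1\le i\le n$, and $|\langle e_i,e_{i'}\rangle|\le\varepsilon^2/2$ for $i\ne i'$. Then $n\le2A^2\varepsilon^{-2}$.*

It follows from $n^2\varepsilon^2\le nA^2+n^2\varepsilon^2/2$.

### 5.3 Three lemmas

For $M\ge CR$ put
$$m_{\theta,M}=m_\theta\big(1-\chi(M^2|y|^2/\theta^2)\big),\qquad F=F_{m_{\theta,M}} .$$

**Lemma 7.** $|\Lambda_{m_\theta}-\Lambda_{m_{\theta,M}}|\le R^C/M$.

*Proof.* On the support of the difference, $|y|\lesssim\theta/M$ and $|\Phi|\sim\theta^2$. Partition the directions $\omega$ into caps of radius $\theta/M$. For a given cap, all three frequencies lie in a cylinder of radius $O(\theta/M)$ about its axis. By (4.5), the velocity components along this axis are pairwise separated by $\gtrsim\mu$.

The level sets in (4.1) are algebraic of bounded degree. Integrating first along the axis therefore gives the bilinear $L^2$ constant $O(\theta M^{-1}\mu^{-1/2})$ for each of the three pairs, with the localized symbol.

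The term in which all profiles are replaced by $Q_{\le\epsilon_0\theta^2}f_j$ vanishes. In each other term, (2.1) applies to one factor and contributes $O(\theta^{-1})$. So the cap contributes at most $CM^{-1}\mu^{-1/2}$ times the product of the $L^2$ norms of the $\mathbf g_j$ on its cylinder. The cylinders overlap at most $R^C$ times on $D_2$ and on $D_3$. Cauchy–Schwarz completes the proof. ∎

**Lemma 8.** *For every measurable $G\subset\mathbb R$,*
$$\int_G|F(t)|\,dt\le(RM)^C\alpha^\kappa,\qquad\alpha=\min_j\sup_{t\in G}\|f_j(t)\|_{j,t}.$$

*Proof.* Put $S=RM$, and let $F_\beta$ have the symbol $m_{\theta,M}\chi_\beta$. Change variables by
$$\xi_j=p_j(r_\beta)\omega_\beta+L_\beta\zeta_j,\qquad\tilde t=\theta^2t,\qquad\tilde f_j=\theta^2f_j,\qquad\psi_j(\zeta_j)=\theta^{-2}\phi_j(\xi_j).$$
Then $\sum\zeta_j=0$. Both the $L^2$ norms and $\int|F_\beta|\,dt$ are preserved.

The components of $\nabla\phi_j$ orthogonal to $\omega_\beta$ are $O(R^C\theta)$. Hence all derivatives of $\psi_j$ of a fixed positive order are $O(R^C)$ near the support. The same holds for $|y|^2/\theta^2=|\xi_1\times\xi_3|^2/(\theta|\xi_3|)^2$, because $\theta^{-1}\xi_1\times\xi_3$ is a polynomial in $\zeta$ with bounded coefficients. So the symbol, as a function of $(\zeta_1,\zeta_3)$, has derivatives bounded by powers of $S$, and its Fourier transform has $L^1$ norm at most $S^C$.

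At a point of the support, take $A$ and $\mathbf e$ from (4.6). Since $|\mathbf e\cdot\omega_\beta|\lesssim\theta$, we have $|L_\beta^{-1}\mathbf e|\sim\theta^{-1}$. The vector
$$(\nabla\psi_1-\nabla\psi_3)\times(\nabla\psi_2-\nabla\psi_3)=\pm AL_\beta^{-1}\mathbf e$$
thus has length $\gtrsim\mu/M$. The second derivative of $\psi_j$ in its direction is comparable to $\partial^2_{\mathbf e}\phi_j$. Hence Lemma 5 applies at this point, with parameter $S^C$.

Cut each $\zeta_j$-space into cubes of side $S^{-C'}$, small enough for Lemma 5. At most $S^C$ triples of cubes meet the support, and their images in the $\xi_j$ variables belong to $\mathcal K_j$. On each triple, write the symbol as a superposition of characters. A character only translates the waves in space.

The wave of a step function is pointwise bounded by the $\ell^2$ norm $\mathcal U_j$ of the free waves of its values. Therefore
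$$\int_{\theta^2G\times\mathbb R^3}|\tilde u_1\tilde u_2\tilde u_3|\le\prod_j\|\tilde u_j\|_{L^\infty(\theta^2G\times\mathbb R^3)}^{1-q}\int(\mathcal U_1\mathcal U_2\mathcal U_3)^q .$$
Lemma 5 now yields
$$\int_G|F_\beta|\,dt\le S^C\prod_ja_{j\beta}^{\,q}\,\alpha_{j\beta}^{1-q}, \tag{5.2}$$
where, with suprema over $K\in\mathcal K_j$ contained in $B_{j\beta}$,
$$a_{j\beta}=\sup_K\|\mathbf g_j\|_{L^2(K)},\qquad\alpha_{j\beta}=\min\Big(\sup_{t\in G}\|f_j(t)\|_{j,t},\ \theta^{-2}\sup_K\|\mathbf g_j\|_{L^1(K)}\Big).$$
We have $\alpha_{j\beta}\le R^Ca_{j\beta}\le R^C$. By (O1), $\sum_\beta a_{2\beta}a_{3\beta}\le R^C$.

Let $0<\varepsilon\le1$. By (5.2), the indices with $\theta^{-2}\|\mathbf g_1\|_{L^1(B_{1\beta})}\le\varepsilon$ contribute at most $S^C\varepsilon^{1-q}$ in total. There are at most $(R/\varepsilon)^C$ other indices, by (O2) and (B) applied to $|\mathbf g_1|$ and $\theta^{-2}1_{B_{1\beta}}$. Each of them contributes at most $S^C\alpha^{1-q}$. Thus
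$$\int_G|F|\le S^C\big(\varepsilon^{1-q}+\varepsilon^{-C}\alpha^{1-q}\big).$$
If $\alpha\le1$, take $\varepsilon$ to be a small power of $\alpha$. Otherwise take $\varepsilon=1$ and use $\alpha\le R^C$. ∎

**Lemma 9.** *If $M\le R^{C_1}$ and $I$ is an interval with $|I|\le R^{C_1}\theta^{-2}$, then*
$$\Big|\int_IF\,dt\Big|\lesssim_{C_1}(\log R)^4\prod_j[f_j].$$

*Proof.* By homogeneity assume $[f_j]=1$, and replace $f_j$ by $1_If_j$. Young's inequality on each triple of boxes, together with (O1), gives for arbitrary profiles
$$|F(t)|\le R^C\theta^2\prod_j\|f_j(t)\|_2 .$$
By (2.1), replacing all profiles by $Q_{\le\nu}f_j$ changes $\int F$ by at most $R^C\theta^2\nu^{-1/2}|I|^{1/2}$. This is at most $1$ for $\nu=R^{C'}\theta^2$.

Let $\hat f_j$ be the Fourier transform in time. We have $\|\hat f_j(\tau)\|_2\le|I|$. Applying (2.1) on dyadic shells $|\tau|\gtrsim|I|^{-1}$ then gives
$$\int_{|\tau|\le2\nu}\|\hat f_j(\tau)\|_2\,d\tau\lesssim\log(2+\nu|I|)\lesssim\log R .$$
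The truncated form is bounded by a constant times
$$\int_{|\tau_j|\le2\nu}\int_{\sum\xi_j=0}\delta(\Phi+\tau_1+\tau_2+\tau_3)\,|m_{\theta,M}|\prod_j|\hat f_j(\tau_j,\xi_j)| .$$
The symbol occupies $O(\log R)$ dyadic shells in $|y|$. Apply Lemma 6(a) on each shell, and then integrate in the $\tau_j$. ∎

### 5.4 Removing the polynomial loss

**Proposition 10.** *Put $\Theta=\min_j\sup_{t,\beta}\theta^{-2}\|f_j(t)\|_{L^1(B_{j\beta})}$. Then*
$$|\Lambda_{m_\theta}|\lesssim\min\big((\log R)^4,\ R^C\Theta^\kappa\big).$$

*Proof.* Lemmas 7 and 8 give $|\Lambda_{m_\theta}|\le(RM)^C\Theta^\kappa+R^C/M$. Choosing $M=CR\max(1,\Theta^{-\kappa'})$ with $\kappa'$ small proves the second bound.

For the first bound, fix $M=R^C$ so that the error in Lemma 7 is at most $1$. Write the bound in Lemma 8 as $R^{C_2}\alpha^\kappa$.

*Step 1: clusters of times.* Choose $\varepsilon_1=R^{-C_2/\kappa}$ and let
$$Z=\{t:\|\mathbf g_3\|_{3,t}>\varepsilon_1\}.$$
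This set is open, and $\int_{\mathbb R\setminus Z}|F|\le1$ by Lemma 8. By (5.1) and (B), for $C$ large, every $R^C\theta^{-2}$-separated subset of $Z$ has at most $R^C$ points. So $Z$ is covered by $n\le R^C$ intervals of length $R^C\theta^{-2}$.

Choose $\varepsilon=(nR^{C_2})^{-1/\kappa}$. By (5.1), there is $H=R^C\theta^{-2}$ such that
$$|\langle e,e'\rangle|\le\varepsilon^2n^{-2}\qquad\text{for }e\in\mathcal D_{j,t},\ e'\in\mathcal D_{j,t'},\ |t-t'|\ge H. \tag{5.3}$$
Merge intervals at distance less than $H$. We obtain at most $n$ intervals $I$ which cover $Z$, are $H$-separated, and have length at most $R^C\theta^{-2}$.

*Step 2: the part of the data used by each cluster.* Fix $j$ and drop it from the notation. Put $\|\mathbf h\|_I=\sup_{t\in I}\|\mathbf h\|_{j,t}$. Let $\mathbf h_I$ be the point nearest to $\mathbf g$, in $L^2$, of the closed convex set $\{\|\mathbf h\|_I\le\varepsilon\}$. Put $\mathbf g_I=\mathbf g-\mathbf h_I$. Then
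$$\operatorname{Re}\langle\mathbf g_I,\mathbf h\rangle\le\operatorname{Re}\langle\mathbf g_I,\mathbf h_I\rangle\qquad\text{whenever }\|\mathbf h\|_I\le\varepsilon .$$
Taking $\mathbf h=0$ gives
$$\|\mathbf g_I\|_2^2+\|\mathbf h_I\|_2^2\le1,\qquad\|\mathbf g_I\|_2^2\le\operatorname{Re}\langle\mathbf g,\mathbf g_I\rangle .$$
By homogeneity, $|\langle\mathbf g_I,\mathbf h\rangle|\le\varepsilon^{-1}\|\mathbf h\|_I$ for every $\mathbf h$. Using this twice, and then (5.3), we get for $I\ne I'$
$$|\langle\mathbf g_I,\mathbf g_{I'}\rangle|\le\varepsilon^{-1}\sup_{t\in I,\,e\in\mathcal D_{j,t}}|\langle\mathbf g_{I'},e\rangle|\le\varepsilon^{-2}\sup_{t\in I,\,e\in\mathcal D_{j,t}}\|e\|_{I'}\le n^{-2}.$$
Hence $Y=\sum_I\|\mathbf g_I\|_2^2$ satisfies $Y\le\|\sum_I\mathbf g_I\|_2\le(Y+1)^{1/2}$. So
$$\sum_I\|\mathbf g_I\|_2^2\le2. \tag{5.4}$$

*Step 3: summation.* Let $f_{j,I}$ be the step function with the same intervals as $f_j$ and with values $\mathbf g_{j,I}$. In $\int_IF$, replace $f_j$ by $f_{j,I}$, one index at a time. Each error contains a profile with values $\mathbf h_{j,I}$. By Lemma 8 with $G=I$, each error is at most $R^{C_2}\varepsilon^\kappa=1/n$. Lemma 9 and (5.4) now give
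$$\Big|\int F\Big|\le4+C(\log R)^4\sum_I\prod_j[f_{j,I}]\lesssim(\log R)^4.\qquad∎$$

## 6. Summation over scales

We finish the proof of Theorem 4. Let $\|f_j\|_{V^2}\le1$ and decompose $f_j=\sum_nf_j^n$ as in (2.2). Let $\mathbf g_j^n$ be the value vector of $f_j^n$.

Apply the atomic decomposition of [KT, Lemma 5.1], which comes from the decreasing rearrangement, to $|\mathbf g_j^n|\in L^2$. It gives disjoint sets $A^n_{j,i}$, $i\in\mathbb Z$, covering the set where $\mathbf g_j^n\ne0$, such that
$$|A^n_{j,i}|\lesssim2^i,\qquad|\mathbf g_j^n|\le\rho^n_{j,i}2^{-i/2}\ \text{ on }A^n_{j,i},\qquad\sum_i(\rho^n_{j,i})^2\lesssim1 .$$
Put $f_j^{n,i}=1_{A^n_{j,i}}f_j^n$ and define $i_\theta$ by $2^{i_\theta}=\theta^4$. The normalized function $f=f_j^{n,i}/\rho_{j,i}^n$ satisfies $[f]\lesssim1$ and
$$\theta^{-2}\|f(t)\|_{L^1(B_{j\beta})}\le R^C\min\big(2^{-|i-i_\theta|/2},\ 2^{-n}/\rho^n_{j,i}\big).$$

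Write $i_j=i_\theta+d_j$. In Proposition 10, bound $\Theta$ by the geometric mean of the six resulting quantities. Since $\rho^n_{j,i}\lesssim1$ and $\kappa$ is small,
$$\big|\Lambda_{m_\theta}(f_1^{n_1,i_1},f_2^{n_2,i_2},f_3^{n_3,i_3})\big|\lesssim\prod_j\big(\rho^{n_j}_{j,i_\theta+d_j}\big)^{2/3}\min\Big((\log R)^4,\ R^C2^{-\kappa\sum_j(n_j+|d_j|)}\Big).$$
For fixed $n_j$ and $d_j$, the product on the right has sum $O(1)$ over $\theta$, by Hölder's inequality. The sum of the minimum over the six integer parameters is $O((\log R)^{10})$.

The decompositions may be inserted into $\Lambda_m$ because the time and frequency supports are bounded. This proves Theorem 4. ∎

## 7. Proofs of the main results

We return to the original variables. Let $\lambda_1\ge\lambda_2\ge1$ be the dyadic sizes of $\langle\xi_1\rangle$ and $\langle\xi_2\rangle$. Let $\mu\in2^{\mathbb Z}$ be the size of $|\xi_3|$.

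Rescaling frequencies by $\lambda_1$ leads to case (K) or (Z) with $\mathfrak m=1/\lambda_1$. The trilinear constant in the original variables is the rescaled one multiplied by $\lambda_1^{1/2}$ for (KGZ), and by $\lambda_1^{-1/2}$ for (Zak).

### Balanced interactions

If $\lambda_1\sim\lambda_2\sim\lambda$, then $\mu\lesssim\lambda$. Theorem 4 gives the $V^2$ constants
$$\lambda^{1/2}L_K,\quad L_K=\log^{10}(2+\lambda/\mu),\qquad\text{for (KGZ)},$$
$$\lambda^{-1/2}L_Z,\quad L_Z=\log^{10}(2+\lambda^2/\mu),\qquad\text{for (Zak)}.$$

### Unbalanced interactions

Let $\ell=\lambda_2/\lambda_1\ll1$, so that $\mu\sim\lambda_1$. After rescaling, $|\Phi|\gtrsim1$; in case (K) this uses $c<1$. Hence some profile has time frequency $\gtrsim1$, and we estimate it by (2.1). For the product of the other two we use the following free-wave constants in $L^2_{t,x}$.

* For $P_{|\xi|\lesssim\ell}(u_1u_3)$ the constant is $O(\ell)$. To see this, decompose into cubes of side $\ell$ and use (4.1) with $|v_1-v_3|\gtrsim1$.
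* In case (K), for $u_2u_j$ with $j=1,3$, the constant is $O(\ell^{3/4})$. This follows from (4.2) and orthogonality of cubes of side $\ell$.
* In case (Z), the endpoint Strichartz estimate [KT] and Bernstein's inequality give $\|u_2\|_{L^2_tL^\infty_x}\lesssim\ell^{1/2}\|f_2\|_{U^2}$. The other factor is placed in $L^\infty_tL^2_x$.

By (2.4), the $V^2$ constants in the original variables are at most
$$C\lambda_1^{1/2}\ell^{2/3}\quad\text{for (KGZ)},\qquad C\lambda_1^{-1}\lambda_2^{1/2}\log^2\lambda_1\quad\text{for (Zak)}.$$
For (Zak), if $f_2$ is measured in $U^2$, the rescaled constant is $O(\ell^{1/2}+\ell\log^2\lambda_1)$. The constant in the original variables then improves to $C\lambda_1^{-1}\lambda_2^{1/2}\log^2(2\lambda_2)$.

### Proof of Theorems 1 and 2

By time reversal it suffices to consider $t\ge0$. For a continuous profile put $\|f\|_*=\sup_T\|1_{[0,T)}f\|_{U^2}$. Let $X$ be the Banach space of pairs of waves whose profiles $(f,h)$ satisfy
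$$\|(f,h)\|_X^2=\sum_{\lambda\ge1}\lambda^{2s'}\|1_{\langle\xi\rangle\sim\lambda}f\|_*^2+\sum_{\mu\in2^{\mathbb Z}}w(\mu)^2\|1_{|\xi|\sim\mu}h\|_*^2<\infty .$$
Here $s'=s+1$ and $l=s$ for (KGZ), while $s'=s$ for (Zak).

The integral equation has the form $z=z_0+\mathcal B(z,z)$, with $z_0$ the free solution and $\mathcal B$ symmetric and real-bilinear. By (2.3), each dyadic piece of $\mathcal B$ is controlled by forms $\Lambda$ with two inputs in $U^2$ and a test profile in $V^2$. For (Zak), the two Schrödinger phases always have opposite signs.

After inserting the weights and the derivatives in the nonlinearities, the constants above become the following.

| Interaction | Output | (KGZ) | (Zak) |
|---|---|---|---|
| balanced | $U$ or $u$ | $\lambda^{-1/2}L_K/w(\mu)$ | $\lambda^{-1/2}L_Z/w(\mu)$ |
| balanced | $N$ | $\mu w(\mu)\lambda^{-2s-3/2}L_K$ | $\mu w(\mu)\lambda^{-2s-1/2}L_Z$ |
| unbalanced | high $U$ or $u$ | $\ell^{1/6}\lambda_2^{-s-1/2}$ | $\lambda_1^{s-l-1}\lambda_2^{1/2-s}\log^2(2\lambda_2)$ |
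| unbalanced | low $U$ or $u$ | $\ell^{s+2/3}\lambda_1^{-s-1/2}$ | $\lambda_1^{-1-s-l}\lambda_2^{s+1/2}\log^2\lambda_1$ |
| unbalanced | $N$ | $\ell^{1/6}\lambda_2^{-s-1/2}$ | $\lambda_1^{l-s}\lambda_2^{1/2-s}\log^2(2\lambda_2)$ |

Every entry is square summable in the lowest frequency, uniformly in the two comparable highest frequencies. There are three cases to check.

* For $\mu\le1$, this follows from
$$\sum_{\mu\le1}\log^{20}(e/\mu)\big(w(\mu)^{-2}+\mu^2w(\mu)^2\big)<\infty .$$
The negative powers of $\lambda$ absorb the powers of $\log\lambda$.
* For (KGZ) with $s\ge-\frac12$, the remaining entries are $\lesssim(\mu/\lambda)^{1/2}L_K$ or $\lesssim\ell^{1/6}$.
* For (Zak) under (1.1), the remaining entries are $\lesssim\lambda^{-\kappa}$ or $\lesssim\lambda_2^{-\kappa}$.

Pair the output with an $\ell^2$ sequence. Apply Cauchy–Schwarz first in the lowest frequency and then in the highest. We obtain
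$$\|\mathcal B(z,z')\|_X\lesssim\|z\|_X\|z'\|_X. \tag{7.1}$$
The dyadic series converges in $X$. It defines the nonlinearity when the regularity is too low for products at a fixed time, and it agrees with the usual product otherwise.

The contraction principle gives a solution for small data. It is unique in a small ball of $X$ and depends analytically on the data. Each dyadic profile has bounded 2-variation, so it has a limit as $t\to\infty$. The dyadic tails are small uniformly in $t$. Hence the solution is continuous and scatters in the data space. ∎

### Proof of Corollary 3

Let $n_L$ be the free wave whose data are the parts of $(n,\partial_tn)(0)$ with $|\xi|\le1$. It is bounded in $H^2$ for $0\le t\le1$. After subtracting $n_L$ from $n$, the first-order data lie in $H^{1/2}\times\dot H^{-1/2}$. On $[0,T]$ the equation becomes
$$z=z_0+\mathcal B(z,z)+\mathcal Lz,$$
where $\mathcal L$ comes from the term $n_Lu$.

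Multiplication by an $H^2$ function is bounded on $H^{\pm1/2}$. The Duhamel operator maps $L^1_t(H^{1/2}\times\dot H^{-1/2})$ to $X$. Hence $\|\mathcal L\|=O(T)$.

Given $\varepsilon>0$, split $z_0=z_0'+z_0''$, where $z_0'$ has bounded frequency support and $\|z_0''\|_X\le\varepsilon$. For the same reason, $\|\mathcal B(z_0',\cdot)\|=O(T)$, with a constant depending on $z_0'$.

Choose $\varepsilon$ small in terms of the constant in (7.1), and then choose $T$ small. The equation for $z-z_0$ is then a contraction on the ball of radius $\varepsilon$ in $X$ restricted to $[0,T]$. The same $z_0'$ and $T$ work for all nearby data, which gives analytic dependence. ∎
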